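\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}{Definition}

\begin{document}

\title{A Randomized Polynomial-Time Isomorphism Test\\ for Groups of Odd Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{group isomorphism problem} asks whether two $N\times N$ multiplication tables describe the same group. Trying all images of a generating set solves it in time $N^{O(\log N)}$. The $p$-groups of class two and exponent $p$ have long been regarded as the bottleneck, and the best previous bound that we know of for them is $N^{\widetilde O(\sqrt{\log N})}$.

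\smallskip
We give a randomized algorithm that runs in time $N^{O(1)}$ on all groups of odd order, and in particular on these $p$-groups. It rests on a $q^{O(n)}$-time isomorphism test for $n\times n\times n$ tensors over $\F_q$, $q$ odd, which works inside any given group of linear maps. The analysis uses the classification of finite simple groups.
\end{abstract}

\section{Introduction}

A group of order $N$ has a generating set of at most $\log_2N$ elements, and an isomorphism is determined by the images of these elements. Two groups given by their multiplication tables can therefore be compared in time $N^{\log_2N+O(1)}$~\cite{Mil78}. Whether polynomial time suffices has been asked since the 1970s. The question also bears on graph isomorphism: group isomorphism reduces to it, so it stands between Babai's quasipolynomial algorithm~\cite{Bab16} and a polynomial one.

\smallskip\noindent\textbf{Example.}
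Let $p$ be an odd prime and let $\beta:\F_p^n\times\F_p^n\to\F_p^m$ be an alternating bilinear map whose values span $\F_p^m$. The rule
\[ (v,w)\cdot(v',w')=\bigl(v+v',\ w+w'+\tfrac12\beta(v,v')\bigr) \]
defines a group of order $N=p^{n+m}$, and every $p$-group of class two and exponent $p$ arises in this way. Two such groups are isomorphic exactly when their bilinear maps agree after changes of basis in $\F_p^n$ and $\F_p^m$. There are about $p^{n^2+m^2}$ changes of basis, whereas polynomial time allows only $p^{O(n+m)}$ steps.

\smallskip\noindent\textbf{Polynomial time for odd order.}
We settle this case, together with all other groups of odd order.

\begin{theorem}\label{thm:groups}
There is a randomized algorithm that, given the multiplication tables of two groups of odd order $N$, decides in time $N^{O(1)}$ whether they are isomorphic. If they are, it outputs an isomorphism and generators for the automorphism group.
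\end{theorem}

\begin{theorem}\label{thm:tensors}
For odd $q$, each of the following problems over $\F_q$ has a randomized algorithm with running time $q^{O(n)}$: isomorphism of $n\times n\times n$ tensors, isomorphism of $n$-dimensional algebras, and linear equivalence of cubic forms in $n$ variables.
\end{theorem}

Both algorithms err with probability at most $1/3$. We do not resolve the problem for groups of even order, since several steps divide by $2$. The proofs depend on the classification of finite simple groups through a theorem of Liebeck~\cite{Lie85}.

\smallskip\noindent\textbf{Ideas in the proof.}
Our measure of progress resembles the one in the sub-packetization bound of Alrabiah and Guruswami for regenerating codes~\cite{AG19}. To bound the size of a family of subspaces of $\F^\ell$, they follow the dimension of the space of linear maps that preserve the subspaces. This dimension starts at $\ell^2$, loses a constant factor with each new subspace, and stays at least $1$. Hence the family has logarithmic size.

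We follow the dimensions of the pieces cut out by subspaces that an unknown isomorphism must respect. In~\cite{AG19} the decay is forced by maps that come with the code, while here we have to produce it. We show that for a tensor of side $a$, guessing $O(a)$ field elements yields subspaces whose stabilizer is smaller by a constant factor on every trilinear piece that remains to be matched (Lemma~\ref{lem:decay}). We match these pieces one after another in the manner of Luks~\cite{Luk82}. There are $O(\log n)$ nested rounds, and the numbers of guessed field elements form a geometric series with sum $O(n)$.

After the first piece is matched, the surviving symmetries form an arbitrary matrix group. If this group is not classical, fixing a few vectors gives the same decay (Lemma~\ref{lem:split}). If it is classical, fixing a few vectors turns the next piece back into an ordinary tensor (Lemma~\ref{lem:linearize}).

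\section{Prior and Related Work}

We mention only worst-case bounds and the methods that we build on.

\smallskip\noindent\textbf{General groups and special classes.}
Rosenbaum~\cite{Ros13} lowered the constant in the exponent of $N^{O(\log N)}$. We know of no earlier $N^{o(\log N)}$ bound for groups of odd order, or for all $p$-groups with $p$ fixed. Polynomial time is known for groups without abelian normal subgroups~\cite{BCQ12}, for groups with abelian Sylow towers~\cite{BQ12}, and for a dense set of orders~\cite{DW21}. None of these results covers the example above.

\smallskip\noindent\textbf{Class two and tensors.}
Li and Qiao~\cite{LQ17} obtained time $q^{O(n)}$ for random inputs by guessing a few slices and computing the linear maps compatible with them. Sun~\cite{Sun23} proved the worst-case bound $N^{O((\log N)^{5/6})}$ for class two and exponent $p$ by treating slices of high and low rank separately. Ivanyos, Mendoza, Qiao, Sun and Zhang~\cite{IMQSZ24} used canonical subspaces from the theory of noncommutative rank to improve this to $N^{\widetilde O(\sqrt{\log N})}$, and to $q^{\widetilde O(n^{3/2})}$ for tensors with $q$ odd. All three ideas appear in Section~\ref{sec:decay}.

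\smallskip\noindent\textbf{Recursion on groups.}
Lifting isomorphisms through a characteristic series by cohomology is standard~\cite{CH03,GQ17}. The two recursion rules of Section~\ref{sec:algorithm} are due to Luks~\cite{Luk82}. The alternative between a cheap splitting and a large natural group is modelled on Babai's algorithm~\cite{Bab16}, with classical groups in place of symmetric groups.

\section{Preliminaries}

Throughout, $p$ is an odd prime. Spaces, modules and dimensions are over $\F_p$ unless another field is named. A \emph{factor} of a module means a composition factor. We write $\Mult(X_1,\dots,X_k)$ for the space of $k$-linear forms, with the action $(gt)(x_1,\dots,x_k)=t(g^{-1}x_1,\dots,g^{-1}x_k)$.

A group is given by generators, and a coset by generators and a representative. For permutation groups, one can compute orders, orbits, pointwise stabilizers, derived series, and kernels and preimages under actions in polynomial time~\cite{Ser03}. We regard a subgroup of $\GL_n(p)$ as a permutation group on $p^n$ vectors, and store each group element together with its matrices on the modules in use. Composition series, homomorphism spaces, isomorphisms and decompositions into indecomposable modules can be computed in randomized polynomial time~\cite{Ron90,CIK97}. Randomized subroutines are repeated until their total error is negligible.

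\begin{lemma}\label{lem:bilinear}
Let $X_1,\dots,X_k$ be spaces. For each $j$ let $\beta_j,\beta_j'$ be bilinear forms on $U_j\times U_j'$, where each of $U_j,U_j'$ is some $X_i$, some $X_i^*$, or the trivial module $\F_p$. The set of $g\in\prod_i\GL(X_i)$ with $g\beta_j'=\beta_j$ for all $j$ can be computed in randomized polynomial time.
\end{lemma}
\begin{proof}
For two tuples of symmetric bilinear forms on one space over a finite field of odd characteristic, one can find an isometry if it exists~\cite{IQ19}, and generators of the isometry group~\cite{BW12}, in randomized polynomial time. We reduce to this case.

Put $X_0=\F_p$ and take the direct sum of two copies of every $X_i$ and two copies of every $X_i^*$. For each $i$ include the four evaluation pairings, symmetrized and extended by zero. Every summand is an intersection of radicals of these forms. An isometry therefore preserves the summands, and acts by one map $g_i$ on the copies of $X_i$ and by its contragredient on the copies of $X_i^*$. Place $\beta_j$, or $\beta_j'$, on the first copy of $U_j$ and the second copy of $U_j'$, and symmetrize. Adding the product form on $X_0\times X_0$ forces $g_0=\pm1$, and we keep the solutions with $g_0=1$.
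\end{proof}

\begin{lemma}\label{lem:core}
Let $\mathcal B$ be a linear space of bilinear forms on $X\times Y$, all of rank at most $\rho$. Among the pairs of subspaces $(P,Q)$ with $\mathcal B(P,Q)=0$ that minimize $\codim P+\codim Q$, there is a unique one with $P$ largest. We call it the \emph{core} of $\mathcal B$. It satisfies $\codim P+\codim Q\le3\rho$ and can be computed in time $p^{O(\dim X+\dim Y)}$.
\end{lemma}
\begin{proof}
If $(P_1,Q_1)$ and $(P_2,Q_2)$ are optimal, then so are $(P_1+P_2,Q_1\cap Q_2)$ and $(P_1\cap P_2,Q_1+Q_2)$, since the four codimensions have the same sum. This gives uniqueness.

The minimum is the noncommutative rank of $\mathcal B$. It is at most twice the rank $\rho_0$ of a symbolic element of $\mathcal B$~\cite{FR04}, and it is computable in polynomial time over any finite field~\cite{IQS18}. A nonzero $\rho_0\times\rho_0$ minor of the symbolic element has degree $\rho_0$ and vanishes to order at least $\rho_0-\rho$ at every $\F_p$-point. The average order of vanishing of a nonzero polynomial is at most its degree divided by $p$~\cite{DKSS13}. Thus $\rho_0-\rho\le\rho_0/3$, and $2\rho_0\le3\rho$.

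To find the core, try each $x\in X$ and let $Y_x=\{y:\mathcal B(x,y)=0\}$. Then $x\in P$ exactly when $\codim Y_x$ plus the noncommutative rank of $\mathcal B$ on $X\times Y_x$ equals the minimum.
\end{proof}

Fix a sufficiently large absolute constant $d_0$. A \emph{classical group} is one of the quasisimple groups $\mathrm{SL}(A)$, $\mathrm{SU}(A)$, $\mathrm{Sp}(A)$, $\Omega(A)$, where $A$ has dimension at least $d_0$ over a finite field $K$ of characteristic $p$. Its \emph{natural modules} are $A$ and $A^*$, viewed over $\F_p$. A \emph{classical product} is a direct product of at most three classical groups, and its natural modules are those of its components. We use~\cite{KL90} for standard facts about these groups.

\section{Linear-algebraic setup of group isomorphism}

We reduce both theorems to the following problem.

\begin{defn}[Transporter instance]
An \emph{instance with $k$ legs} consists of a permutation group $H$ of degree $D$, $H$-modules $X_1,\dots,X_k$ called the \emph{legs}, an affine space $\Sigma$ on which $H$ acts by affine maps, and points $\omega,\omega'\in\Sigma$. Every factor of the translation module $M$ of $\Sigma$ must be a factor of $\Mult(X_1,\dots,X_k)$. The task is to compute $\{h\in H:h\omega'=\omega\}$, which is empty or a coset.
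\end{defn}

\begin{theorem}\label{thm:transporter}
An instance with at most three legs, each of dimension at most $n$, can be solved in randomized time $p^{O(n)}$ times a polynomial in the input size.
\end{theorem}

Theorem~\ref{thm:tensors} follows at once. Take $H=\GL_n(q)^3$ or $\GL_n(q)$, and view the legs $\F_q^n$ and $(\F_q^n)^*$ over the prime field. In each of the three problems, the space of inputs is a quotient of a threefold tensor product over $\F_p$. The rest of this section deduces Theorem~\ref{thm:groups}.

Let $G,G'$ have odd order $N>1$. They are solvable~\cite{FT63}. Let $p$ be the least prime dividing the order of the socle of $G$, and let $B$ and $B'$ be the Sylow $p$-subgroups of the two socles. Every isomorphism maps $B'$ to $B$, and $B$ is a semisimple module for $\bar G=G/B$. One recursive call finds all isomorphisms $G'/B'\to\bar G$. We may thus identify the two quotients and assume that $\Aut(\bar G)$ is known.

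\subsection{Matching the modules}

The group $\Aut(\bar G)$ permutes the at most $N$ isomorphism classes of simple $\bar G$-modules. Each of $B,B'$ involves at most $\log_2N$ of them. We match these by dynamic programming, as in~\cite{Luk99,BQ12}.

List the distinct constituents of $B$. For every set $S$ of $j$ constituents of $B'$, compute the automorphisms that carry $S$ to the first $j$ constituents of $B$ and respect multiplicities. They form a coset or the empty set. To obtain them, choose which member of $S$ goes to the $j$th constituent, and make one orbit computation in the coset already found for the rest of $S$. There are at most $N$ sets $S$.

Unless this refutes isomorphism, we can now identify $B'$ with $B$ as a module. Using Lemma~\ref{lem:bilinear} to find intertwining maps, we also get generators of
\[ H=\{(\alpha,\zeta)\in\Aut(\bar G)\times\GL(B):\ \zeta(gb)=\alpha(g)\zeta(b)\text{ for all }g,b\}. \]

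\subsection{Matching the extension classes}

The groups $G,G'$ define classes $\omega,\omega'\in\mathrm H^2(\bar G,B)$. A pair in $H$ is induced by an isomorphism $G'\to G$ exactly when it carries $\omega'$ to $\omega$, and two lifts of the same pair differ by a $1$-cocycle. The cohomology group, the action of $H$ on it, and the lifts are computed by linear algebra on cochains in time $N^{O(1)}$. It remains to find legs.

Choose a characteristic series of $\bar G$ with elementary abelian quotients. Let $V$ be the direct sum of those quotients that are $p$-groups, and put $U=V^*\oplus\F_p$.

\begin{prop}\label{prop:legs}
For $j\le2$ and every $(\bar G\rtimes H)$-module $W$, each $H$-factor of $\mathrm H^j(\bar G,W)$ is an $H$-factor of $U^{\otimes j}\otimes W$.
\end{prop}
\begin{proof}
Use induction on the length of the series, the case $\bar G=1$ being clear. Let $C$ be its last nontrivial term. By the Lyndon--Hochschild--Serre spectral sequence, each factor occurs in some $\mathrm H^{j-i}(\bar G/C,\mathrm H^i(C,W))$. By induction it occurs in $U^{\otimes(j-i)}\otimes\mathrm H^i(C,W)$.

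If $p\nmid|C|$, then $\mathrm H^i(C,W)$ is zero for $i>0$ and is a submodule of $W$ for $i=0$. If $C$ is a $p$-group, then $W$ has an invariant filtration with $C$ acting trivially on the quotients. The factors of $\mathrm H^i(C,W)$ then occur in $\mathrm H^i(C,\F_p)\otimes W$. Finally, $\mathrm H^1(C,\F_p)=C^*$ and $\mathrm H^2(C,\F_p)=C^*\oplus\Lambda^2C^*$.
\end{proof}

So $\omega,\omega'$ form an instance with legs $U^*,U^*,B^*$, each of dimension at most $1+\log_pN$. Theorem~\ref{thm:transporter} solves it in time $N^{O(1)}$. The recursion on $\bar G$ has at most $\log_2N$ levels, which proves Theorem~\ref{thm:groups}.

\section{Geometric decay for trilinear forms}\label{sec:decay}

Let $t\in\Mult(X,Y,Z)$. Its \emph{slice} at $z\in Z$ is $t_z=t(\cdot,\cdot,z)$, which we also view as a map $X\to Y^*$. Slices at vectors of $Y$ are defined in the same way.

\begin{defn}
For $z_0,\dots,z_j\in Z$, let $\cF(z_0,\dots,z_j)$ be the space of linear maps on $X\oplus Y^*$ that preserve the subspaces $X$ and $Y^*$ and the graphs of $t_{z_0},\dots,t_{z_j}$.
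\end{defn}

This is the space of~\cite{AG19} for a particular family of subspaces. It is also the endomorphism algebra of the tuple of slices.

\begin{lemma}\label{lem:decay}
Let $t,t'\in\Mult(X,Y,Z)$, where $a=\dim X\ge\dim Y,\dim Z$, and let $\Gamma=\GL(X)\times\GL(Y)\times\GL(Z)$. In time $p^{O(a)}$ one can compute a subgroup $H\le\Gamma$, an $H$-submodule $M$ containing $t$, and at most $p^{5a}$ elements $g_j\in\Gamma$, with the following properties.
\begin{enumerate}
\item[(a)] Each $g_jt'$ lies in $M$, and each $g\in\Gamma$ with $gt'=t$ lies in some coset $Hg_j$.
\item[(b)] Each factor of $M$ occurs in $\Mult(X,Y)$, in $\Mult(X,Z)$, or in $\Mult(X',Y',Z')$ for factors $X',Y',Z'$ of $X,Y,Z$ with
\[ \dim X'+\dim Y'+\dim Z'\le\dim X+\dim Y+\dim Z-a/5 . \]
\end{enumerate}
\end{lemma}

\begin{proof}
There are three cases, which exhaustive search distinguishes in time $p^{O(a)}$.

\smallskip\noindent\emph{Case 1: every slice at a vector of $Y$ or $Z$ has rank at most $4a/5$.}
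We build a flag $X=F_0\supset F_1\supset\dots\supset F_m$, stopping when $t$ vanishes on $F_m\times Y\times Z$. Given $F_i$, restrict $t$ to $F_i\times Y\times Z$. Let $\bar Y,\bar Z$ be the quotients of $Y,Z$ by the vectors whose slices are now zero. Say $c=\dim\bar Z\le\dim\bar Y$, the other case being symmetric.

If some $z\in\bar Z$ has a slice of rank greater than $c/4$, choose one and let $F_{i+1}$ be the kernel of that slice in $F_i$. Otherwise let $(P,Q)$ be the core of these slices on $F_i\times\bar Y$, and put $F_{i+1}=P$. Here $\codim P+\codim Q\le3c/4<\dim\bar Y$. So $Q\ne0$, and the definition of $\bar Y$ gives $P\ne F_i$. In both situations $0<\dim(F_i/F_{i+1})\le4a/5$.

A step that chooses among $p^c$ vectors lowers the dimension by more than $c/4$. Repeat the construction for $t'$, trying every vector at each such step and abandoning a run as soon as a dimension differs from that for $t$. This gives at most $p^{4a}$ flags, including the preimage of $(F_i)$ under every isomorphism. Keep those on whose last term $t'$ vanishes, and let the $g_j$ carry them to $(F_i)$. Take $H$ to be the stabilizer of $(F_i)$ and $M=\Mult(X/F_m,Y,Z)$.

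\smallskip
In the remaining cases we exchange $Y$ and $Z$ if necessary and fix $z_0\in Z$ whose slice has rank greater than $4a/5$. In particular $\dim Y>4a/5$.

\smallskip\noindent\emph{Case 2: for some $z_1,\dots,z_4$, every factor of $X$ under $\cF(z_0,\dots,z_4)$ has dimension at most $4a/5$.}
Try all of the at most $p^{5a}$ preimages $z_0',\dots,z_4'$. For each choice, Lemma~\ref{lem:bilinear} finds the pairs in $\GL(X)\times\GL(Y)$ that carry every $t'_{z_i'}$ to $t_{z_i}$. They form a coset of the unit group of $\cF(z_0,\dots,z_4)$, or the empty set. Take $H$ to be this unit group times $\GL(Z)$, and $M=\Mult(X,Y,Z)$.

\smallskip\noindent\emph{Case 3: for all $z_1,\dots,z_4$, some factor has dimension greater than $4a/5$.}
We show that the slices then behave like elements of a finite field. Fix $z_1,\dots,z_j$ with $j\le4$, and decompose $(t_{z_0},\dots,t_{z_j})$ into indecomposable tuples of maps. Suppose that the indecomposable $E_X\to E_Y$ occurs $m$ times, and let $K$ be the residue field of its local endomorphism ring. That ring contains a copy of $K$. The corresponding simple $\cF$-module is $K^m$, and it occurs $\dim_KE_X$ times in $X$.

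For the factor of dimension greater than $4a/5$, this forces $\dim_KE_X=1$ and $\dim_KE_Y\le1$. By its rank, $t_{z_0}$ is nonzero on $E_X$. Hence on a direct summand that occupies more than $4/5$ of $X$ we have
\[ t_{z_i}=t_{z_0}\,\theta_i\qquad(1\le i\le j), \]
where $\theta_1,\dots,\theta_j$ are scalars generating $K$. Call the Galois orbit of $(\theta_1,\dots,\theta_j)$ the \emph{type} of $(z_1,\dots,z_j)$. By the Krull--Schmidt theorem, types are well defined, are compatible with passing to subtuples, and are preserved by isomorphisms that respect $z_0$.

Every slice has rank less than $a/5$ or greater than $4a/5$, according to whether its scalar is zero. So the vectors with slices of rank less than $a/5$ form a subspace $Z_0$. Two entries of a tuple that have equal scalars are congruent modulo $Z_0$.

Choose $z_1$ whose scalar has the largest degree $e$ over $\F_p$, and fix $z\in Z$. If $z'$ has the same type as $z$, then $(z_1,z,z')$ has type $(\theta_1,\theta,\theta^{p^i})$ for a unique $i$ modulo $\deg\theta$. If $z'$ and $z''$ give the same $i$, the tuple $(z_1,z,z',z'')$ shows that $z'-z''\in Z_0$. This has two consequences.
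\begin{itemize}
\item The vectors with the type of $z$ lie in at most $\deg\theta$ classes modulo $Z_0$. Fewer than $p^{e+1}$ elements of $\overline{\F}_p$ have degree at most $e$, so $\dim(Z/Z_0)\le e$.
\item The vectors $z'$ for which $(z_1,z')$ has the type of $(z_1,z)$ lie in at most $[\F_p(\theta_1,\theta):\F_p(\theta_1)]\le a/e$ classes.
\end{itemize}

Now try all preimages $z_0',z_1'$, discarding those for which $t'$ and $z_0'$ do not fall under Case 3. Define $Z_0'$ from $t'$. Apply the second consequence to $t'$, once for each vector in a basis of $Z/Z_0$. This leaves at most $(a/e)^e\le2^a$ candidates for the map $Z/Z_0'\to Z/Z_0$ induced by an isomorphism, and we can list them by computing types.

Let $(P,Q)$ be the core of $\{t_z:z\in Z_0\}$, so that $\codim P+\codim Q<3a/5$. Let $H$ consist of the elements that preserve $P,Q,Z_0$ and act trivially on $Z/Z_0$. For each candidate choose, if possible, an element $g_j$ that induces it and carries $Z_0'$ and the core for $t'$ to $Z_0$ and $(P,Q)$. Let $M$ be the space of forms vanishing on $P\times Q\times Z_0$, that is,
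\[ M=\Mult(X/P,Y,Z)+\Mult(X,Y/Q,Z)+\Mult(X,Y,Z/Z_0). \]
In each of the first two terms a leg has lost more than $a/5$ dimensions. The third term is a sum of copies of $\Mult(X,Y)$.
\end{proof}

\section{The transporter algorithm}\label{sec:algorithm}

We need two lemmas about matrix groups. They are proved in the appendices.

\begin{lemma}\label{lem:split}
Let $G\le\GL(X)$ be irreducible, with $\dim X=x$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $|G|\le p^{Cx}$, where $C$ is an absolute constant.
\item[(ii)] For some four vectors of $X$, every factor of $X$ under their pointwise stabilizer has dimension at most $2x/3$.
\item[(iii)] $G$ has a normal classical subgroup for which $X$ is a natural module.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:linearize}
Let $k\in\{2,3\}$, and let $L\le\prod_{i=1}^k\GL(X_i)$ be a classical product for which the $X_i$ are natural modules of dimension at most $a$. In time $p^{O(a)}$ one can find a subgroup $L_1$ of index $p^{O(a)}$ with the following properties.
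\begin{enumerate}
\item[(a)] Let $\Sigma$ be an affine $L$-space whose translation module is a factor of $\Mult(X_1,\dots,X_k)$. Then either $|\Sigma|\le p^a$, or there is an injective $L_1$-equivariant affine map $\Sigma\to\Mult(X_1,\dots,X_k)$, computable in time $p^{O(a)}$.
\item[(b)] Let $\hat L\le\prod_i\GL(X_i)$ be the group fixing all $L_1$-invariant bilinear forms of the kinds allowed in Lemma~\ref{lem:bilinear}. Then $[\hat L:L_1]\le p^{O(a)}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:transporter}]
We use two rules.

\emph{Union rule.} If all solutions lie in cosets $H_1h_j\subseteq H$, solve the instance $(H_1,\omega,h_j\omega')$ for each $j$. The answers merge into one coset, whose group is generated by the stabilizer of $\omega$ in $H_1$ and the quotients of the solutions found.

\emph{Chain rule.} For a maximal submodule $M'\subset M$, first solve the instance on $\Sigma/M'$. If the answer is $H'h$, continue with the group $H'$, the space $\omega+M'$ and the points $\omega,h\omega'$.

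Call an instance \emph{simple} if $M$ and all legs are simple modules. A factor of $\Mult(X_1,\dots,X_k)$ occurs in $\Mult(X_1',\dots,X_k')$ for some factors $X_i'$ of $X_i$, which we find by trying all choices. The chain rule therefore reduces an instance to a sequence of at most $\dim M$ simple ones.

We use induction on $k$. For $k\le1$ a simple instance has $|\Sigma|\le p^n$, and an orbit computation solves it. Once the case $k=2$ is known, we can intersect cosets $H_1g_1$ and $H_2g_2$ in $\GL_m(p)$ in time $p^{O(m)}$. Indeed, $H_1\times H_2$ acts on matrices by $u\mapsto h_1uh_2^{-1}$, and we need the pairs that carry $g_1g_2^{-1}$ to the identity. Now consider a simple instance with $k\in\{2,3\}$.

\smallskip\noindent\emph{Step 1: the kernel.}
The kernel $H_0$ of the action on the legs acts trivially on $M$, so it acts on $\Sigma$ by translations. These translations form a submodule of $M$. If they form all of $M$, linear algebra gives a solution in $H_0$. It also lets us correct each generator of $H$ by an element of $H_0$ so that it fixes $\omega$. The corrected generators and the kernel of $H_0\to M$ generate the stabilizer of $\omega$, and we are done. Otherwise $H_0$ acts trivially on $\Sigma$. We then replace $H$ by its image in $\prod_i\GL(X_i)$ and take preimages at the end.

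\smallskip\noindent\emph{Step 2: a leg that is not classical.}
Test (i) and (ii) of Lemma~\ref{lem:split} for the image of $H$ on each leg. If (i) holds, use the union rule to pass to the kernel on that leg, which leaves instances with fewer legs. If (ii) holds for a leg of dimension $x$, pass to the stabilizer of the four vectors, which has index at most $p^{4x}$, and recurse by the chain rule.

\smallskip\noindent\emph{Step 3: all legs are classical.}
Otherwise the image of $H$ on each $X_i$ has a normal classical subgroup $G_i$. The quotient is solvable of order $p^{O(a)}$, where $a=\max_i\dim X_i$. Let $L$ be the last term of the derived series of $H$. It lies in $\prod_iG_i$ and maps onto each $G_i$.

Modulo the center of $\prod_iG_i$, the group $H\cap\prod_iG_i$ is a subdirect product of nonabelian simple groups. It is therefore a product of diagonal subgroups, and it equals the image of $L$. In particular $[H:L]\le p^{O(a)}$. Since $d_0$ is large, every isomorphism between these simple groups is induced by a semilinear map between natural modules~\cite[Chapter 2]{KL90}. So $L$ agrees modulo the center with a classical product for which all legs are natural. Both groups are perfect, so they are equal.

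By Clifford's theorem $M$ is a semisimple $L$-module. Thus $\Sigma$ is a product of at most $n^3$ affine $L$-spaces $\Sigma_j$ with simple translation modules. Pass to the subgroup $L_1$ of Lemma~\ref{lem:linearize} by the union rule. The components with $|\Sigma_j|\le p^a$ will be handled last, by orbit computations. Each other component becomes a condition $gt_j'=t_j$ on $k$-linear forms.

\smallskip\noindent\emph{Step 4: two legs.}
Lemma~\ref{lem:bilinear} solves all these conditions at once inside $\hat L$. An orbit computation on the cosets of $L_1$ in $\hat L$ then intersects the answer with $L_1$.

\smallskip\noindent\emph{Step 5: three legs.}
Solve each condition separately in the full group $\prod_i\GL(X_i)$. To do so, apply Lemma~\ref{lem:decay} and the union rule, and recurse by the chain rule with the legs provided by part (b) of that lemma. Then intersect the resulting cosets with each other and with $L_1$, using the case $k=2$.

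\smallskip\noindent\emph{Running time.}
Consider the recursion tree whose nodes are the simple instances with exactly $k$ legs. All other work at a node, including instances with fewer legs, takes time $D^{O(1)}p^{O(n)}$. Attach to a node the numbers
\[ s=\sum_i\dim X_i,\qquad \I=\dim\bigotimes_i\End(X_i)=\prod_i(\dim X_i)^2 . \]
Children arise only in Steps 2 and 5. Let $x$ be the dimension of the leg treated in Step 2, and let $x=a$ in Step 5. The node has at most $n^6p^{O(x)}$ children. In each child no leg is larger than before, $s$ is smaller by at least $x/5$, and $\I$ is at most $(14/15)^2$ times its previous value. A path with $m$ edges therefore satisfies
\[ 1\le\I\le(14/15)^{2m}\,n^6 , \]
so $m=O(\log n)$. The values of $x$ along the path sum to at most $15n$. The product of the numbers of children along any path is thus at most $n^{O(\log n)}p^{O(n)}=p^{O(n)}$. This bounds the number of leaves, and the theorem follows.
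\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:split}}

Choose a field $K$, as large as possible, such that $X$ is a $K$-space on which $G$ acts semilinearly. Put $d=\dim_KX$. If $d<d_0$, then (i) holds. Otherwise equip $X$ with a nondegenerate unitary, symplectic or orthogonal form that $G$ preserves up to scalars and field automorphisms, or with the zero form if there is none. If $G$ contains the classical group of this form, then (iii) holds.

If it does not, then by Aschbacher's theorem~\cite{Asc84}, \cite[Theorem 1.2.1]{KL90}, $G$ lies in a subgroup from one of the geometric classes $\mathcal C_1,\dots,\mathcal C_8$ or from the almost simple class. By Liebeck's theorem~\cite{Lie85}, a group in the last class has order less than $|K|^{3d}$ modulo scalars, unless it is an alternating or symmetric group on its fully deleted permutation module. Conclusions (i) and (ii) pass to subgroups, so it suffices to check each class. Irreducibility and our choices exclude $\mathcal C_1$ (subspaces), $\mathcal C_3$ (extension fields) and $\mathcal C_8$ (forms). Let $\kappa$ generate $K$. An element fixing both $v\ne0$ and $\kappa v$ is $K$-linear.

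\begin{itemize}
\item $\mathcal C_2$: the group permutes $m\ge2$ direct summands of equal dimension. Fix a vector with nonzero components in exactly $\lfloor m/2\rfloor$ of them. Its stabilizer preserves their sum, which gives (ii).
\item $\mathcal C_4$: the group preserves a decomposition $X=A\otimes_KA'$ with $2\le\dim_KA\le\dim_KA'$. View $X$ as $\Hom_K(A^*,A')$. Fix an injective $v$, together with $\kappa v$, $v\alpha$ and $v\beta$, where $\alpha,\beta$ generate the $K$-algebra $\End_K(A^*)$. The stabilizer acts by scalars on $A$, which gives (ii).
\item $\mathcal C_5$: up to scalars, the group preserves a structure $X=A\otimes_{K_0}K$ over a proper subfield. Fix $v$ and $\kappa v$ with $0\ne v\in A$. The stabilizer preserves every $\lambda A$, $\lambda\in K$, which gives (ii).
\item $\mathcal C_6$ (normalizers of groups of symplectic type) and $\mathcal C_7$ (tensor powers, with $d=m^u$ and $m,u\ge2$): the orders are at most $x|K|d^{O(\log d)}$ and $x\,u!\,|K|^{um^2}$. Both give (i), as does Liebeck's bound.
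\item The deleted permutation module of degree $m$: fix the vector with $\lfloor m/4\rfloor$ entries $1$, as many entries $-1$, and all other entries $0$. Its stabilizer preserves the largest level set, which has $m/2+O(1)$ points. This gives (ii). \qed
\end{itemize}

\section{Proof of Lemma~\ref{lem:linearize}}

Let the components of $L$ act on spaces $A_j$ over fields $K_j$. The natural modules are simple, with endomorphism fields $K_j$. So on their sum $L$ spans the algebra $\cS=\prod_A\End_K(A)$, which has one term for each isomorphism class. In this appendix ``bounded'' means bounded by an absolute constant, and $d_0$ is taken large compared with all such constants.

A \emph{projection} $f\in\cS$ is given by decompositions $A_j=B_j\oplus B_j'$, which must be orthogonal when $A_j$ carries a form. It projects onto $B_j$ and acts on $A_j^*$ by the transpose. Let $L_f\le L$ be the product of the groups $\mathrm{SL}$, $\mathrm{SU}$, $\mathrm{Sp}$ or $\Omega$ of the spaces $B_j$. Call $f$ \emph{small of rank $m$} if $m$ is a bounded positive multiple of $8$, and every $B_j$ has $K_j$-dimension $m$ and is hyperbolic when there is a form. Projections $f,f'$ are \emph{orthogonal} if $ff'=f'f=0$. We use the following standard facts for small $f$.
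\begin{itemize}
\item The involution $r_f=1-2f$ lies in $L_f$, and the elements $gf$ with $g\in L_f$ span $f\cS f$.
\item By Witt's theorem, $L$ is transitive on bounded tuples of orthogonal small projections of given ranks. Any bounded set of vectors and small projections lies under one small projection.
\item For $\cS$-modules $W,W'$, restriction is a bijection $\Hom_{\cS}(W,W')\to\Hom_{f\cS f}(fW,fW')$. The same holds with $f'\cS f'$ in place of $\cS$ when $f'\ge f$.
\end{itemize}
Write $\tilde f$ for the idempotent $(1-r_f)/2$ of the group algebra $\F_p[L]$. It acts on every $L$-module, and it acts on natural modules as $f$.

\begin{lemma}\label{lem:natural}
Let $W$ be an $L$-module with $\tilde f\tilde f'W=0$ for all orthogonal small $f,f'$ of rank $8$. Then for each such $f$, the space $\tilde fW$ lies in a sum of natural submodules of $W$.
\end{lemma}
\begin{proof}
Splitting projections into pieces of rank $8$ shows that on $W$ we have $\tilde f\tilde f'=0$ and $\widetilde{f+f'}=\tilde f+\tilde f'$ for all orthogonal small $f,f'$. The group $L_{1-f}$ is generated by the $r_{f'}$ with $f'$ orthogonal to $f$, since they generate a normal subgroup that is noncentral in every component. Hence $L_{1-f}$ acts trivially on $\tilde fW$.

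We first prove the following claim. If $f$ is small, $s$ is bounded, and $g_1,\dots,g_s\in L_f$ satisfy $\sum_ig_if=0$, then $\sum_ig_i$ vanishes on $\tilde fW$. The argument adapts the linear combination of unitaries used in quantum algorithms~\cite{CW12}.

By adding pairs $1,r_f$ we may assume $s\ge6$ and $p\nmid s$. Let $F$ be the sum of $s$ orthogonal copies of $f$, the first being $f$, and identify $FA_j$ with $fA_j\otimes\F_p^s$. Even permutations of the copies lie in $L$, and those that fix the first copy lie in $L_{1-f}$, because these alternating groups are perfect. So they identify $\tilde FW$ with $\tilde fW\otimes\F_p^s$, on which $g=\mathrm{diag}(g_1,\dots,g_s)$ acts blockwise.

Let $J$ be the all-ones matrix and $\delta=f\otimes J/s$. This is a small projection conjugate to $f$, and $F-\delta$ is small too. The even permutations lie in $L_{1-\delta}$, so multiplying $\tilde\delta$ by one of them on either side does not change its action on $W$. Hence $\tilde\delta$ acts as $\kappa\otimes J$ for some operator $\kappa$ on $\tilde fW$. Comparing ranks shows that $\kappa$ is invertible.

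The assumption gives $\delta g\delta=0$, and transposing gives $\delta g^{-1}\delta=0$. So $\delta$ is orthogonal to $g\delta g^{-1}$, and $\tilde\delta g\tilde\delta$ vanishes on $W$. This says that $\kappa(\sum_ig_i)\kappa=0$, which proves the claim.

Next, every element of $f\cS f$ is a sum of boundedly many elements $gf$ with $g\in L_f$. Indeed, the $j$th component of $L_f$ contains a root subgroup $\{1+\lambda\nu:\lambda\in K_j'\}$ with $[K_j:K_j']\le2$. The elements $g\nu g'$ span the $j$th part of $f\cS f$, which has bounded dimension over $K_j'$, and
\[ \lambda\,g\nu g'=g(1+\lambda\nu)g'f+g\,r_f\,g'f . \]
By the claim, the action of such a sum on $\tilde fW$ depends only on its value in $f\cS f$, and depends on it additively. So $\tilde fW$ is an $f\cS f$-module for every small $f$. It is therefore a sum of modules $fA$ with $A$ natural.

Finally, let $f$ have rank $8$ and let $\phi:fA\to\tilde fW$ be a homomorphism. For each small $f'\ge f$ it extends uniquely to a homomorphism $f'A\to\tilde f'W$. Boundedly many such $f'$ lie under a common small projection. So the extensions agree, and they define an additive map $A\to W$ that commutes with every $L_{f'}$. These groups contain all root elements and thus generate $L$. Hence the image of $\phi$ lies in a natural submodule.
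\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linearize}]
Choose a projection $f_0$ such that each $f_0A_j$ has bounded $K_j$-dimension at least $32$, and each $(1-f_0)A_j$ has $K_j$-dimension divisible by $4$ and is hyperbolic when there is a form. Put $L_1=L_{1-f_0}$. This is the stabilizer in $L$ of boundedly many vectors of the natural modules, so it has index $p^{O(a)}$. It contains the central element that acts as $-1$ on every $(1-f_0)A_j$. The fields, forms and projections are found by linear algebra and search over vectors.

An element of $\hat L$ fixes the $L_1$-fixed vectors and commutes with all $L_1$-homomorphisms among the legs and their duals. So it comes from the product of the full isometry groups, or general linear groups, of the spaces $(1-f_0)A_j$. Thus $[\hat L:L_1]\le\prod_j4|K_j|$, which proves (b).

For (a), put $\cT=\Mult(X_1,\dots,X_k)$, and write the translation module as $M=W/W'$ with submodules $W'\subset W\subseteq\cT$. Take orthogonal small projections $f_1,\dots,f_k$ of rank $8$ and put $\varepsilon=\tilde f_1\cdots\tilde f_k$.

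\smallskip\noindent\emph{The case $\varepsilon M=0$.}
We check that $\tilde f_1\tilde f_2M=0$, which is the assumption itself when $k=2$. For $k=3$, the space $\tilde f_1\tilde f_2\cT$ consists of the components with one argument under each of $f_1$, $f_2$ and $f'=1-f_1-f_2$. As an $L_{f'}$-module it is a sum of natural modules, and $\tilde f_3$ kills none of them. So $\tilde f_1\tilde f_2M\ne0$ would imply $\varepsilon M\ne0$.

Lemma~\ref{lem:natural} now applies to $M$. If $\tilde f_1M\ne0$, then $M$ is natural. Otherwise all conjugates of $r_{f_1}$ act trivially, and $M$ is trivial. In both cases $|\Sigma|\le p^a$.

\smallskip\noindent\emph{The case $\varepsilon M\ne0$.}
Call a tuple in $X_1\times\dots\times X_k$ \emph{separated} if it is an $L$-translate of a tuple in $f_1X_1\times\dots\times f_kX_k$. This does not depend on the numbering of the $f_i$. Let $\cT_0$ be the submodule of forms that vanish on all separated tuples. We construct the map in three stages.

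First we embed $M$ in $\cT/\cT_0$. We have $\varepsilon\cT=\bigoplus_\sigma S_\sigma$, where $\sigma$ ranges over permutations and $S_\sigma=\Mult(f_{\sigma(1)}X_1,\dots,f_{\sigma(k)}X_k)$. The group $\prod_iL_{f_i}$ acts on this space through the semisimple algebra $\bigotimes_if_i\cS f_i$, which it spans. Since $\varepsilon W'\ne\varepsilon W$, there is an equivariant map $\psi$ from $\varepsilon\cT$ to some $S_\sigma$ that kills $\varepsilon W'$ but not $\varepsilon W$. Renumber so that this $\sigma$ is the identity.

An equivariant map $S_\sigma\to S_{\mathrm{id}}$ is a sum of maps that permute the arguments and apply to each an $f_i\cS f_i$-homomorphism between two modules of the form $f_iX_l$. Each such homomorphism extends to the legs. Hence there is an $L$-endomorphism $b$ of $\cT$ such that $\psi(\varepsilon t)$ is the restriction of $bt$ to $f_1X_1\times\dots\times f_kX_k$ for all $t$. Then $bW'\subseteq\cT_0$ and $bW\not\subseteq\cT_0$. Since $M$ is simple, $b$ embeds it in $\cT/\cT_0$.

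Second, we embed $\cT/\cT_0$ in $\cT$ as an $L_1$-module. Identify isomorphic legs. By Witt's theorem, a tuple is separated if its entries in each module are linearly independent over $K_j$, and distinct entries are orthogonal under all $L$-invariant pairings. Given any $(x_1,\dots,x_k)$, choose $u_i\in f_0X_i$ that are orthogonal to all the $x_l$ and independent modulo their span, and whose mutual pairings are the negatives of those of the $x_i$. There is room for this by the choice of $f_0$. Both $(x_i+u_i)_i$ and $(x_i-u_i)_i$ are separated. Adding the two resulting identities for $t\in\cT_0$ gives
\[ t(x_1,x_2)=-t(u_1,u_2) \]
when $k=2$, and
\[ t(x_1,x_2,x_3)=-t(x_1,u_2,u_3)-t(u_1,x_2,u_3)-t(u_1,u_2,x_3) \]
when $k=3$. So $\cT_0$ maps injectively to the sum of the components of $\cT$ with at least two arguments under $f_0$. That sum is a direct sum of trivial and natural $L_1$-modules, so the injection has an equivariant left inverse. Thus $\cT_0$ is an $L_1$-direct summand of $\cT$, and its complement is isomorphic to $\cT/\cT_0$.

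Third, we show that $\mathrm H^1(L_1,\cT)=0$. As an $L_1$-module, $\cT$ is a direct sum of tensor products of at most three natural modules. With no natural module, the cohomology vanishes because $L_1$ is perfect. With one or three, it vanishes because a central element acts as $-1$. With two, it classifies extensions of one natural module by another. Such an extension satisfies the hypothesis of Lemma~\ref{lem:natural} for $L_1$ and is generated by the image of $\tilde f$, so it splits.

The cocycle of the affine action on $\Sigma$ therefore becomes a coboundary under our embedding $M\to\cT$. So the embedding is the linear part of an $L_1$-equivariant affine map $\Sigma\to\cT$. To compute such a map, take any nonzero $L$-homomorphism $M\to\cT/\cT_0$, an $L_1$-equivariant section of $\cT\to\cT/\cT_0$, and a trivialization of the cocycle. Each is found by solving a linear system.
\end{proof}

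\end{document}
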